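\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\bt}{{\bar t}}
\newcommand{\be}{{\bar\eta}}
\newcommand{\RR}{\mathfrak R}
\newcommand{\GG}{\mathfrak G}
\newcommand{\BB}{\mathfrak B}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
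\newcommand{\cA}{\mathcal A}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\hG}{\widehat G}
\begin{document}
\title{Counting $\ell$-adic local systems over a family of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to T$ be a family of smooth projective curves over a scheme of finite type over $\ZZ[1/\ell]$, let $S\subseteq X$ be finite \'etale over $T$, and let $G$ be a reductive group over $\Ql$, not necessarily connected. At each point of $T$ with values in a finite field, we count the irreducible $G$-local systems on the geometric fibre of $X-S$ that have prescribed local monodromies, tame or wild, and are fixed by Frobenius. We prove that these numbers, for all curves of the family and in all characteristics at once, are the traces of Frobenius on a single virtual mixed sheaf on $T$. The global monodromy group may be prescribed as well. On each fibre this gives the Lefschetz type formula conjectured by Deligne, which H.~Yu proved for tame local systems of rank $2$ in odd characteristic.
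\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider a smooth projective curve over $\mathbb F_q$. Frobenius permutes the irreducible $\ell$-adic local systems of a given rank on its base change to $\overline{\mathbb F}_q$. In rank $2$, Drinfeld \cite{Dr} computed the number of fixed points of the $k$-th iterate and found an expression
\[\sum_\alpha m_\alpha\alpha^k,\]
with integers $m_\alpha$ and $q$-Weil integers $\alpha$. Following \cite{Yu3}, we say that such a function of $k$ is \emph{of Lefschetz type}. Deligne \cite[2.15]{De15} conjectured that the same holds in any rank on a punctured curve, once the local monodromies are prescribed. Related conjectures are due to Kontsevich \cite{Ko}.

Deligne and Flicker \cite{DF} treated principal unipotent monodromies at two or more places, and Arinkin treated split semisimple monodromies in general position (see \cite{De15}). Yu settled the unramified case in every rank \cite{Yu1} and the regular semisimple generic case \cite{Yu2}. Our starting point is his theorem in \cite{Yu3}, which covers all tame monodromies in rank $2$ and odd characteristic. Recently Abe and Yu \cite{AY} expressed tame counts on liftable varieties of any dimension by a fixed point formula on a $p$-adic moduli space, leaving open the nature of the eigenvalues. For general reductive groups, the counting results we know are on the automorphic side \cite{Gr,Yu4,Fu}.

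The known explicit formulas have a second feature: they are uniform in the curve. That of \cite{Yu1}, for instance, is a universal polynomial in $q$ and the Frobenius eigenvalues on $H^1$. It is therefore the trace function of a virtual sheaf on the moduli space of curves over $\ZZ[1/\ell]$. In this article we show that such a sheaf always exists, for any family of curves, any reductive group and any ramification.

\subsection{Main results}
\subsubsection{}
Let $T$ be a scheme of finite type over $\ZZ[1/\ell]$. Let $X\to T$ be smooth and projective, with geometrically connected fibres of dimension one. Let $S\subseteq X$ be a closed subscheme that is finite \'etale over $T$, and put $U=X-S$. By a \emph{point} of $T$ we mean an element $t\in T(\kappa)$ with $\kappa$ a finite field. We write $\bt$ for a geometric point above it and $\Fr_t$ for its Frobenius. A \emph{virtual mixed sheaf} is a $\ZZ$-linear combination of constructible $\Ql$-sheaves, each pointwise pure of some integer weight in the sense of \cite[1.2.2]{De80}.

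Let $G$ be a reductive group over $\Ql$, possibly disconnected. A \emph{$G$-local system} is a continuous homomorphism from the fundamental group to $G(\Ql)$, taken up to conjugation. Its \emph{monodromy group} is the Zariski closure of the image. It is \emph{semisimple} if this group is reductive, and \emph{irreducible} if moreover its centralizer is finite modulo the centre of $G$. For connected $G$, irreducible means that the image lies in no proper parabolic subgroup.

\subsubsection{}
Two homomorphisms from an inertia group $I_x$ to $G$ are \emph{equivalent} if they are isomorphic in every algebraic representation of $G$. This is the same as conjugacy when $G=GL_n$. It is also the same when $G$ is connected and the monodromy is tame and quasi-unipotent (Lemma \ref{tame}).

A \emph{family of local monodromies} $\RR$ is given by the following data.
\begin{itemize}
\item Finitely many \'etale morphisms of finite type $X_i\to X$ whose images cover $S$.
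\item For each $i$, a unipotent element $u_i\in G$ and a $Z_G(u_i)$-local system $r_i$ with finite monodromy on $X_i\times_XU$.
\end{itemize}
A geometric point of $X_i$ above $x\in S_\bt$ gives a homomorphism $w\mapsto r_i(w)u_i^{t_\ell(w)}$ on $I_x$, where $t_\ell:I_x\to\ZZ_\ell$ is a surjection. We require that its equivalence class $\RR_x$ depend only on $x$, in every geometric fibre.

If $T=\mathrm{Spec}\,\mathbb F_q$, every Frobenius-stable collection of quasi-unipotent local monodromies arises in this way. By Grothendieck's monodromy theorem, no other collection comes from a local system fixed by a power of Frobenius.

\subsubsection{}
Let $E_\bt$ be the set of $G$-local systems on $U_\bt$ whose monodromy at each $x\in S_\bt$ is equivalent to $\RR_x$, and which satisfy one of the following conditions, chosen once and for all:
\begin{enumerate}
\item[i.] they are irreducible;
\item[ii.] they are semisimple;
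\item[iii.] their monodromy group is conjugate to a given reductive subgroup $H\subseteq G$.
\end{enumerate}

\begin{theorem}\label{main}
The sets $E_\bt^{\Fr_t}$ are finite. There is a virtual mixed sheaf $\mathcal N$ on $T$, of weights $\geq0$, such that
\[|E_\bt^{\Fr_t}|=\Tr(\Fr_t,\mathcal N_\bt)\]
for every finite field $\kappa$ and every $t\in T(\kappa)$. For each $t$, the function $k\mapsto|E_\bt^{\Fr_t^k}|$ is of Lefschetz type.
\end{theorem}

In particular, $\sum|m_\alpha|$ and the weights of the $\alpha$ are bounded independently of the curve of the family and of the characteristic. Taking $T=\mathrm{Spec}\,\mathbb F_q$ and $G=GL_2$, we obtain the Lefschetz assertion of the main theorem of \cite{Yu3}, with no hypothesis on the characteristic or on the ramification.

The divisibility by the Jacobian conjectured in \cite[6.3]{De15} also holds in families.

\begin{coro}\label{pic}
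Suppose that $G$ is connected, with centre of dimension $r$, and that we are in case i or ii. Then $|E_\bt^{\Fr_t}|/|\Pic^0_{X_t}(\kappa)|^r$ is the trace function of a virtual mixed sheaf on $T$, and is of Lefschetz type at each point.
\end{coro}

When $T$ has points of different characteristics, the theorem relates the counts at different primes.

\begin{coro}\label{nf}
Let $T$ be an open subset of the spectrum of the ring of integers of a number field $F$. There is a virtual $\ell$-adic representation of $\mathrm{Gal}(\overline F/F)$ whose trace at $\Fr_{\mathfrak p}$ is $|E_{\bar{\mathfrak p}}^{\Fr_{\mathfrak p}}|$ for almost all $\mathfrak p$. Suppose that for infinitely many $\mathfrak p$ some power of $\Fr_{\mathfrak p}$ has a fixed point in $E_{\bar{\mathfrak p}}$. Then $\Fr_{\mathfrak p}$ itself has one for a set of primes of positive lower density.
\end{coro}

\begin{remark}
Here is what we do not prove.
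\begin{enumerate}
\item The sheaf $\mathcal N$ is not explicit. We recover neither the formulas of \cite{Yu3} in terms of Higgs bundles nor the dominant term. We do not know whether $\mathcal N$ can be taken lisse for a tame family.
\item For wild monodromy and general $G$, equivalence can be coarser than conjugacy (cf.\ \cite{Lar}). We do not separate the conjugacy classes within an equivalence class.
\item We say nothing about varieties of dimension greater than one.
\end{enumerate}
\end{remark}

\subsection{The method}
We use the Langlands correspondence only for $GL_n$, and we compute no term of the trace formula exactly. The coefficients of the $L$-functions of tensor constructions on a local system are eigenvalues of Hecke operators. By purity, polynomials in these coefficients approximate the characteristic function of the set we want to count, with an error smaller than any given power of $q$. The truncated traces of the corresponding operators are sums over the points of stacks of finite type over $T$. The count is thus approximated to all orders by trace functions. Since it is an integer, Borel's rationality criterion makes the approximation exact. Finally, we write the set of $G$-local systems as a quotient, with finite fibres, of a set of $GL_n$-local systems on covers.

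Several ingredients are borrowed. Detecting monodromy groups by poles of $L$-functions inside a trace formula is Langlands's proposal \cite{Lan}. Traces of Hecke operators are studied through stacks of modifications in \cite{FN}, and with a varying constant field in \cite{ST}. Over a fixed function field, cusp forms are isolated by Hecke operators in \cite{CX}. Borel's criterion is used as in Dwork's proof of rationality \cite{Dw}. Recognizing a group from dimensions of invariants goes back to \cite{LP,KLV}.

\section{Notation and preliminaries}
We fix an isomorphism $\iota:\Ql\cong\mathbb C$. At a point with values in $\kappa$, the letter $q$ denotes $|\kappa|$. If $t$ is a closed point of $T$, then $t_k$ is the corresponding point over the extension of degree $k$ of its residue field.

\subsection{Approximable functions}
A function on the points of a Deligne--Mumford stack of finite type over $\ZZ[1/\ell]$ is \emph{geometric} if it is the trace function of a virtual mixed sheaf. Geometric functions form a ring and are stable under pullback. We use two further operations.

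First, they are stable under summation over the fibres of a representable morphism of finite type, by Grothendieck's trace formula and \cite[3.3.1]{De80}. Second, let $\varphi$ be geometric on a representable finite \'etale cover. Then the product of $\varphi$ over the closed points of each fibre is geometric: represent $\varphi$ by a $\ZZ/2$-graded sheaf and apply tensor induction with Koszul signs.

Let $\Omega$ be a disjoint union of sets $\Omega_{t,k}$, indexed by the closed points $t$ of $T$ and the integers $k\geq1$. For a function $f$ on $\Omega$, we write
\[f\prec q^a\]
if for each $t$ there is a constant $C_t$ such that $|f|\leq C_tq^a$ on all the $\Omega_{t,k}$. Here $q$ refers to the point $t_k$. Let $\cA$ be a ring of functions each of which is $\prec q^a$ for some $a$. Its \emph{closure} $\hA$ is the ring of those $f$ such that, for every $a$, there is $f'\in\cA$ with $f-f'\prec q^{-a}$.

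A function on the points of $T$ is \emph{approximable} if it lies in the closure of the ring of geometric functions. For example, $1/|GL_m(\kappa)|$ is approximable, as one sees by expanding it in powers of $q^{-1}$.

\begin{lemm}\label{borel}
Let $N$ be approximable, with values in $\frac1e\ZZ$ for some integer $e\geq 1$. There is a geometric function $N'$ of weights $\geq0$ such that, for each closed point $t$, the function $k\mapsto N'(t_k)$ is of Lefschetz type and equals $N(t_k)$ for $k$ large. If for each $t$ the numbers $N(t_k)$ count the fixed points of the powers of a permutation, then $N=N'$.
\end{lemm}
\begin{proof}
Fix $t$. For every $\epsilon>0$, the sequence $N(t_k)$ differs by $O(\epsilon^k)$ from a finite sum $\sum m_\alpha\alpha^k$, with integers $m_\alpha$ and Weil numbers $\alpha$. So $\sum N(t_k)z^k$ is meromorphic on $\mathbb C$, with simple poles, and its polar parts are those of the functions $m_\alpha\alpha z/(1-\alpha z)$.

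By Borel's theorem \cite{Bo}, a power series with integer coefficients that is meromorphic in a disc of radius greater than $1$ is rational. Hence $N(t_k)=\sum m_\alpha\alpha^k$ for large $k$, with a finite sum. By Fatou's lemma the $\alpha$ that occur are algebraic integers, so their weights are $\geq0$.

Choose a geometric function $N_1$ with $N-N_1\prec q^{-1}$, and let $N'$ be its part of weights $\geq0$. Two exponential sums whose difference tends to zero have the same terms with $|\alpha|\geq1$. Thus $N'(t_k)=\sum m_\alpha\alpha^k$ for all $k$.

In the last case, both $N(t_k)$ and $N'(t_k)$ are integer sequences satisfying $a_{kl}\equiv a_k\pmod l$ for all primes $l$. For $N'$ this holds because the $\alpha$, with their multiplicities, are stable under Galois conjugation. Taking $l$ large shows that the two sequences agree.
\end{proof}

\subsection{Specialization}\label{spec}
Until the last step of the proof, $T$ is normal and integral. Let $\be$ be its geometric generic point and $\GG$ the absolute Galois group of its function field. To \emph{shrink} $T$ is to replace it by a dense open subset of its normalization in a finite purely inseparable extension. After shrinking we may enlarge $S$, prescribing trivial monodromy at the new points. So we assume that $S_\be$ has at least three points and that the $X_i$ are finite over $U$.

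Put $\pi=\pi_1(U_\be)$. The open normal subgroups $N\subseteq\pi$ that are stable under the outer action of $\GG$ are cofinal. For such an $N$, let $U_N$ be the corresponding cover. Let $\Pi$ be the quotient of $\pi$ by the closed normal subgroup generated by the wild inertia groups of $N$. We call $\Pi$ an \emph{admissible quotient}. It is an extension of $\pi/N$ by the tame fundamental group of $U_N$, so it is topologically finitely generated.

After shrinking $T$, the curve $U_N$ spreads out over a finite \'etale cover of $T$, with a smooth compactification and an \'etale boundary. For each point $t$ we then have an analogous quotient $\Pi_\bt$ of $\pi_1(U_\bt)$. There is a surjective specialization map $\Pi\to\Pi_\bt$, which sends inertia groups onto inertia groups \cite[XIII]{SGA1}. Through it we regard representations of $\Pi_\bt$ as representations of $\Pi$, with the same global and local monodromy.

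Two choices of specialization differ by an element of $\GG$, and $\Fr_t$ is induced by an element of $\GG$. So if $\PP$ is a $\GG$-stable set of classes of representations of $\Pi$, the subset $\PP_\bt$ of those that factor through $\Pi_\bt$ is well defined and is permuted by $\Fr_t$. Any given open subgroup of $\Pi$ contains the kernels of all specialization maps, after shrinking $T$.

\begin{lemm}\label{H2}
Let $Z$ be a finite $\Pi$-module. There is an admissible quotient $\Pi_1$ above $\Pi$ such that, after shrinking $T$, the inflation map $H^2(\Pi_\bt,Z)\to H^2(\Pi_{1,\bt},Z)$ is zero for all $t$.
\end{lemm}
\begin{proof}
Choose an open normal subgroup $N_0$ of $\Pi$ that is contained in the image of $N$ and acts trivially on $Z$. Let $N_0/N_1$ be its largest abelian quotient killed by $|Z|$. Then $N_1$ is open and normal in $\Pi$. Shrink $T$ so that $N_1$ contains the kernels of specialization.

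The tame fundamental group of an affine curve is projective \cite[Theorem 1.2]{ESS}. So the image of $N_0$ in $\Pi_\bt$ has cohomological dimension at most $1$. Every homomorphism from this image to $Z$ vanishes on the image of $N_1$. Comparing the Hochschild--Serre spectral sequences for these two subgroups, we see that every class in $H^2(\Pi_\bt,Z)$ is inflated from $\Pi/N_1$.

Since $U_\be$ is an affine curve, $H^2(\pi,Z)=0$. Hence the finite group $H^2(\Pi/N_1,Z)$ dies in $H^2(\pi/N',Z)$ for some $\GG$-stable $N'$. The admissible quotient defined by $N'$ has the required property.
\end{proof}

\section{Constructible sets of local systems for $GL_n$}

\subsection{Statement}\label{setup}
Fix an admissible quotient $\Pi$. Let $J$ be a finite \'etale $T$-scheme and $\varpi:Y\to U\times_TJ$ a finite \'etale cover. Let $n$ be a locally constant function on $Y$ with positive integer values. Let a finite group $\Delta$ act compatibly on $J$ and $Y$, trivially on $U$, and preserving $n$.

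For $j\in J_\be$, the cover $Y_j$ corresponds to a finite $\pi$-set $A_j$. Put $\hG_j=\prod_{a\in A_j}GL_{n(a)}$. A local system $L$ of rank $n$ on $Y_j$ is the same as a section $\sigma:\pi\to\hG_j\rtimes\pi$ up to conjugation by $\hG_j$. Let $\EE$ be the set of pairs $(j,L)$ such that $L$ is irreducible on each connected component of $Y_j$ and $\varpi_*L$ factors through $\Pi$.

A \emph{construction} at $j$ is an algebraic representation $W$ of $\hG_j\rtimes\Gamma$, where $\Gamma$ is a finite quotient of $\pi$ through which $\pi$ acts on $A_j$. It gives a semisimple local system $W(L)=W\circ\sigma$ on $U_\be$.

For a local system $\cF$ on a geometric fibre of $U$, put $h(\cF)=\dim H^0(\cF)$. Let $u_e(\cF)$ be the number of unipotent indecomposable summands of dimension $e$ in the $\cF|_{I_x}$, summed over the points $x$ of $S$ in that fibre.

A subset of $\EE$ is \emph{constructible} if, for each $j$, it is defined by a finite Boolean combination of conditions
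\[h(W(L))=d\qquad\text{or}\qquad u_e(W(L))=d.\]
By inducing representations, we may also use dimensions of invariants under open subgroups of $\pi$.

\begin{theorem}\label{GLn}
Let $\PP\subseteq\EE$ be constructible and stable under $\GG\times\Delta$, and let $\varepsilon:\Delta\to\{\pm1\}$ be a character. After shrinking $T$, the sets $\PP_\bt^{\delta\Fr_t}$ are finite and the function
\begin{equation}\label{twisted}
t\longmapsto\frac1{|\Delta|}\sum_{\delta\in\Delta}\varepsilon(\delta)\,|\PP_\bt^{\delta\Fr_t}|
\end{equation}
is approximable.
\end{theorem}

\subsection{Local monodromy}
\begin{lemm}\label{local}
Let $W$ be a construction, $x\in S_\be$, and $\tau$ an irreducible representation of $I_x$ with finite image. Let $J_e$ be the indecomposable unipotent representation of $I_x$ of dimension $e$. The multiplicity of $\tau\otimes J_e$ as a direct summand of $W(L)|_{I_x}$ is a bounded function of $L$ with constructible level sets.
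\end{lemm}
\begin{proof}
We may assume that $\tau$ factors through the image of $I_x$ in a finite quotient of $\pi$, for otherwise the multiplicity is zero. Let $\pi'\subseteq\pi$ be the preimage of that image. The corresponding cover has a boundary point $y$ with inertia group $I_x$, and $\tau$ extends to $\pi'$. We must count the summands $J_e$ of $\cF=W(L)\otimes\tau^\vee$ at $y$.

The cover has at least two other boundary points. For each odd prime $l$ different from the characteristic, Kummer theory gives a character $\xi_l$ of $\pi'$ of order $l$ that is unramified at $y$ and ramified at all the others. The number $u_e(\mathrm{Ind}_{\pi'}^\pi(\cF\otimes\xi_l))$ is the sum of the multiplicities of $J_e$ in $\cF\otimes\xi_l$ at all boundary points. A point $y'\neq y$ contributes only if $\xi_l^{-1}$ is a constituent of $\cF|_{I_{y'}}$, and this happens for at most $\mathrm{rank}\,\cF$ primes $l$. The multiplicity at $y$ is therefore the minimum of these numbers over a fixed finite set of primes.
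\end{proof}

\subsection{Reduction to one linear condition}
For a semisimple local system $\cF$ on $U_\bt$, define additive invariants
\[b_2=h,\qquad b_1=\dim H^1(X_\bt,\jmath_*\cF),\qquad b_0=u_1-h,\qquad b_w=u_{1-w}\quad(w<0),\]
where $\jmath:U_\bt\to X_\bt$ is the inclusion. The numbers $h$, $u_e$ and the Euler characteristic $\chi_c$ are linear combinations of the $b_w$.

Suppose that $\cF$ comes from a Weil sheaf that is $\iota$-pure of weight $0$. Then $H^2_c(U_\bt,\cF)$ has weight $2$ and dimension $b_2$. The space $H^1_c(U_\bt,\cF)$ has integer weights $w\leq1$, and its part of weight $w$ has dimension $b_w$. This follows from \cite[1.8.4, 3.2.3]{De80} and the exact sequence
\[0\to H^0(U_\bt,\cF)\to\bigoplus_x\cF^{I_x}\to H^1_c(U_\bt,\cF)\to H^1(X_\bt,\jmath_*\cF)\to0.\]

Put $\BB=[J/\Delta]$. The cover $Y$ descends to $U\times_T\BB$, and each $b\in\BB(\kappa)$ gives a curve $Y_b$ over $\kappa$. Concretely, $b$ is a pair $(j,\delta)$ with $\delta\Fr_t(j)=j$, and $Y_b$ is the form of $Y_j$ with Frobenius $\delta\Fr_t$. Thus \eqref{twisted} is a sum over the $b$ above $t$, with weights $\varepsilon(b)/|\Aut\,b|$.

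The groups $\hG_j$ form a locally constant group on $U\times_T\BB$. A \emph{construction over $\BB$} is a local system $\cW$ with finite monodromy on $U\times_T\BB$, endowed with an algebraic action of this group. It sends a Weil local system $L$ on $Y_b$ to a Weil local system $\cW(L)$ on $U_t$.

Shrink $T$ so that $Y$ has a smooth compactification $\overline Y$ over $J$ with \'etale boundary.

\begin{prop}\label{basic}
Let $D$ be a $\Delta$-invariant effective divisor supported on the boundary of $\overline Y$. Let $\cW_w$ be finitely many constructions over $\BB$, and let $c$ be a locally constant function on $\BB$. Let $\mathbf Q_\bt$ be the set of pairs $(j,L)$, with $j\in J_\bt$ and $L$ a local system of rank $n$ on $Y_j$, such that $L$ is irreducible on each component, has Artin conductor $D_j$, and satisfies
\[\sum_wb_w(\cW_w(L))=c(j).\]
Then the conclusion of Theorem \ref{GLn} holds for $\mathbf Q_\bt$.
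\end{prop}

This is proved in Sections \ref{spectral} and \ref{geometric}.

\begin{proof}[Proof of Theorem \ref{GLn}, assuming Proposition \ref{basic}]
To the constructions that define $\PP$ we add $\varpi_*L\otimes\Ql[\pi/N]$, where $N$ defines $\Pi$. By the Grothendieck--Ogg--Shafarevich formula, its Euler characteristic decides whether $\varpi_*L$ is tame on $U_N$, that is, whether it factors through $\Pi_\bt$. After shrinking $T$, these constructions spread out to a single construction $\cW$ over a finite \'etale cover $J_1$ of $J$. By \S\ref{spec}, the invariants $h$ and $u_e$ of an element of $\EE_\bt$ are the same at $\bt$ and at $\be$.

Let $d(j,L)$ be the vector of the numbers $b_w(\cW_{j'}(L))$, where $w$ varies and $j'$ runs over the fibre of $J_1\to\BB$ at $j$. Since $\PP$ is stable under $\GG\times\Delta$, membership in $\PP_\bt$ is a condition on $d$ that is locally constant on $\BB$. The conductors of the elements of $\PP_\bt$ are bounded independently of $t$. By Grothendieck--Ogg--Shafarevich, $d$ is bounded on all local systems of bounded conductor. We replace $J$ by a finite \'etale $J$-scheme that records the conductor and the vector $d$. We are then reduced to the set defined by ``conductor $=D$ and $d=d^0$'', where $D$ and $d^0$ are locally constant on $\BB$.

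For such a set we argue by descending induction on the minimum over $J$ of the Euclidean norm $\|d^0\|$. The set is empty when this minimum is large. The equation
\[\langle d,d^0\rangle=\langle d^0,d^0\rangle\]
has the form required in Proposition \ref{basic}: take for $\cW_w$ the direct image from $J_1$ of $d^0_w$ copies of $\cW$. By Cauchy--Schwarz, any solution $d^1\neq d^0$ has $\|d^1\|>\|d^0\|$. The pairs $(j,d^1)$, with $d^1$ such a solution within the bound on $d$, form a finite \'etale $J$-scheme with an action of $\Delta$. The induction hypothesis applies to it, and we subtract its count.
\end{proof}

\section{The spectral side}\label{spectral}
We keep the data of Proposition \ref{basic}. Replacing $\BB$ by a gerbe over it does not change the weighted sums over $b$. So we may assume that $\Ql(1)$ has a square root on $\BB$; it suffices to adjoin a square root of the finite order part of the cyclotomic character. This gives a geometric function $q^{1/2}$ on $\BB$, which is real but may have either sign. We use it to normalize the Satake isomorphism. In estimates, powers of $q$ are the positive ones.

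\subsection{Parameters}
Let $b\in\BB(\kappa)$. Let $\mathrm{Bun}_b(\kappa)$ be the groupoid of vector bundles of rank $n$ on $\overline Y_b$ with a surjection onto $\mathcal O_D$. Put $\mathcal H_b=L^2(\mathrm{Bun}_b(\kappa))$. This is the $L^2$-space of level $K_1(D)$ for the product of the groups $GL_n$ over the function fields of the components of $Y_b$. We do not divide by the centre.

The space $\mathcal H_b$ is a sum of direct integrals of the $K_1(D)$-fixed vectors in representations induced from unitary discrete representations of Levi subgroups \cite{MW2}. The discrete representations of $GL_m$ are the Speh representations \cite{MW1}. By Lafforgue's theorem \cite[VI.9, VI.10, VII.5]{Laf}, each representation that occurs therefore has a \emph{parameter} $L$. This is a Weil local system on $Y_b$ whose Frobenius classes are the Satake parameters. On each component it has the form
\begin{equation}\label{param}
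L=\bigoplus_iL_i\otimes\Big(\Ql(\tfrac{r_i-1}2)\oplus\Ql(\tfrac{r_i-3}2)\oplus\dots\oplus\Ql(\tfrac{1-r_i}2)\Big),
\end{equation}
with $L_i$ irreducible and $\iota$-pure of weight $0$.

The cuspidal representations attached to the $L_i$ have vectors fixed by the principal congruence subgroup of level $D$. The local Langlands correspondence preserves depth \cite{ABPS}, so the ramification breaks of $L$ are bounded in terms of $D$. For a given construction $\cW$, the Betti numbers of $\cW(L)$ are thus bounded independently of $b$ and $L$.

Let $\Omega_{t,k}$ be the set of pairs $(b,L)$, with $b$ above $t_k$ and $L$ a parameter that occurs in $\mathcal H_b$. Let $\cA$ be the ring of functions on $\Omega$ generated by $q^{\pm1/2}$, the locally constant integer-valued functions on $\BB$, and the coefficients of the $L$-functions
\[\mathrm L(z,\cW(L))=\frac{\det(1-z\Fr\mid H^1_c(U_\bt,\cW(L)))}{\det(1-z\Fr\mid H^2_c(U_\bt,\cW(L)))}.\]
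Here $\cW$ runs over the $\cW_w$, the constructions $\varpi_*L$ and $\varpi_*\End L$, and their duals. By \eqref{param}, complex conjugation replaces $\cW$ by its dual. So $\cA$ and $\hA$ are stable under complex conjugation.

\subsection{Separating the weights}
\begin{lemm}\label{sep}
Let $R\in\hA[[z]]$. Suppose that at each point of $\Omega$ we have $R=PQ$, where $P$ is a polynomial, $Q$ is a rational function and $P(0)=Q(0)=1$. Suppose that the inverse roots of $P$ have absolute value $1$, that the inverse zeros and poles of $Q$ have absolute value at most $q^{-1/2}$, and that the number of all these is bounded. Then the characteristic function $e_d$ of $\{\deg P=d\}$ lies in $\hA$, and $P,Q\in\hA[[z]]$.
\end{lemm}
\begin{proof}
Let $p_i$ and $r_i$ be the coefficients of $P$ and $R$. The $i$-th coefficient of $Q$ is $\prec q^{-i/2}$. Hence $r_i-p_i\prec q^{-1/2}$, and $r_i\prec q^{(d_0-i)/2}$, where $d_0$ bounds $\deg P$.

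Let $e$ be a characteristic function and let $f\in\hA$ satisfy $f-e\prec q^{-a}$ with $a>0$. Then $3f^2-2f^3-e\prec q^{-2a}$, and by iterating we get $e\in\hA$. We have $|p_d|=1$ if $\deg P=d$, and $p_d=0$ if $\deg P<d$. Therefore
\[\Big(1-\sum_{d'>d}e_{d'}\Big)|r_d|^2-e_d\prec q^{-1/2}.\]
By descending induction, $e_d\in\hA$ for all $d$.

We now work on the support of $e_d$, for $d\geq1$. The polynomial $P^*=\bar p_dP$ is monic. Suppose that $P'\in\hA[z]$ is monic of degree $d$ and that $P^*-P'\prec q^{-a}$ with $a\geq1/2$. For $a=1/2$ we can take $P'=z^d+\bar r_d\sum_{i<d}r_iz^i$. We have
\[R=p_dP'Q+p_d(P^*-P')+p_d(P^*-P')(Q-1).\]
The coefficients of $P'$ are $\prec1$, so Euclidean division by $P'$ preserves our estimates. Truncate $R$ and $Q$ in a sufficiently high degree, and let $R'\in\hA[z]$ be the remainder of the truncation of $R$. The identity above gives $R'-p_d(P^*-P')\prec q^{-a-1/2}$. Hence
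\[P^*-(P'+\bar r_dR')\prec q^{-a-1/2}.\]
It follows that $P^*\in\hA[z]$. Since $p_d=\overline{P^*(0)}$, we get $P\in\hA[z]$ and $Q=R/P\in\hA[[z]]$.
\end{proof}

The lemma also applies on a subset of $\Omega$ whose characteristic function lies in $\hA$: we extend $R$ by $1$ outside it.

\begin{prop}\label{indicator}
Let $\phi$ be the characteristic function of the set of $(b,L)\in\Omega$ whose underlying geometric local system lies in $\mathbf Q_\bt$. Then $\phi\in\hA$.
\end{prop}
\begin{proof}
We first remove the parameters that are not pure. Let $\Omega^{\leq w}$ be the subset where $\End L$ has weights $\leq w$. It is all of $\Omega$ for $w$ large. Suppose that $w\geq1$ and that the characteristic function of $\Omega^{\leq w}$ lies in $\hA$. On this subset, apply Lemma \ref{sep} to
\[R=\mathrm L(q^{-(w+2)/2}z,\varpi_*\End L)^{-1}.\]
The group $H^1_c$ has weights $\leq w+1$, so $P$ comes from the part of $H^2_c$ of weight $w+2$. If the weight $w$ occurs in $\End L$, it is the highest weight $2(\max r_i-1)$. The corresponding part of $\End L$ then contains a Tate twist of some $\End L_i$, which has geometric invariants. Thus $P=1$ exactly on $\Omega^{\leq w-1}$. By descending induction, the characteristic function of $\Omega^{\leq0}$ lies in $\hA$.

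On $\Omega^{\leq0}$, the sheaves $L$ and $\cW(L)$ are $\iota$-pure of weight $0$. Apply Lemma \ref{sep} to $\mathrm L(q^{-1}z,\cW(L))^{-1}$. This isolates the factor of weight $2$. Remove it, and apply the lemma successively, after rescaling $z$, to the weights $1,0,-1,\dots$ of $H^1_c$. We find that the level sets of each $b_w(\cW(L))$ have their characteristic functions in $\hA$.

It remains to express the conditions defining $\mathbf Q_\bt$ through these numbers. The sheaf $L$ is geometrically irreducible on each component if and only if $h(\varpi_*\End L)$ is the number of geometric components of $Y_b$. In that case $L$ comes from a cuspidal representation with a $K_1(D)$-fixed vector, so its conductor is at most $D$ \cite{JPSS}. Equality is then a condition on the degree of the conductor. That degree is
\[\sum_C n(C)\chi(C)-\chi_c(\varpi_*L)-\sum_eu_e(\varpi_*L),\]
where $C$ runs over the geometric components of $\overline Y_b$. The remaining condition is already stated in terms of the $b_w$.
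\end{proof}

\section{The geometric side}\label{geometric}

\subsection{Truncated traces}
By Harder's theorem \cite{Ha}, a cusp form vanishes at any bundle whose Harder--Narasimhan slopes have a large gap. The bound depends only on the genus and on $\deg D$. Indeed, if $\mathcal E_1\subset\mathcal E$ is a step of the filtration with $\mathrm{Ext}^1(\mathcal E/\mathcal E_1,\mathcal E_1(-D))=0$, the constant term along $\mathcal E_1$ equals the value at $\mathcal E$.

Let $\cU$ be the open substack of $\mathrm{Bun}$ where the bundle has degree $0$ on each geometric component and all its slopes lie in $[-c_0,c_0]$. It is of finite type over $\BB$. For $c_0$ large, it supports the degree $0$ part of every cusp form in every $\mathcal H_b$. Multiplication by its characteristic function $1_\cU$ is an orthogonal projection of finite rank on $\mathcal H_b$.

\begin{prop}\label{trace}
For each $f\in\cA$ there are Hecke operators $\mathsf T_{f,b}$ on $\mathcal H_b$ that act by $f(b,L)$ on the representations with parameter $L$. The function
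\[t\longmapsto\sum_{b\mapsto t}\frac{\varepsilon(b)}{|\Aut\,b|}\Tr(1_\cU\mathsf T_{f,b})\]
is approximable.
\end{prop}
\begin{proof}
Let $y$ be a closed point of $Y_b$ and $\mu$ a dominant coweight of $GL_{n(y)}$. Let $\mathsf T_{y,\mu}$ be the operator that sums over the modifications at $y$ of relative position $\mu$. Let $V_\lambda$ be the representation of $GL_{n(y)}$ of highest weight $\lambda$. By the Satake isomorphism there are Laurent polynomials $c_{\lambda\mu}$ with integer coefficients, independent of $y$, such that $\sum_\mu c_{\lambda\mu}(q_y^{1/2})\mathsf T_{y,\mu}$ has eigenvalue $\Tr(\Fr_y,V_\lambda(L))$.

Let $\mathcal Z\to U\times_T\BB$ classify the pairs $(e,\mu)$, where $e\geq1$ and $\mu$ assigns a dominant coweight to each point of the fibre of $Y$. It is a disjoint union of finite \'etale covers. At a closed point $x$ of $U_t$, the coefficient of $z^{e\deg x}$ in the Euler factor of $\mathrm L(z,\cW(L))$ is $\Tr(\Fr_x,\mathrm{Sym}^e\cW(L))$. This is the eigenvalue of $\sum_\mu\varphi(x,e,\mu)\prod_{y\mid x}\mathsf T_{y,\mu_y}$, where
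\[\varphi(x,e,\mu)=\sum_\lambda\Tr\big(\Fr_x,\Hom(\boxtimes V_\lambda,\mathrm{Sym}^e\cW)\big)\prod_{y\mid x}c_{\lambda_y\mu_y}(q_y^{1/2}).\]
Here $\lambda$ and $\mu$ run over the $\Fr_x$-invariant assignments, and $\Hom$ is taken with respect to $\hG_j$. The function $\varphi$ is geometric on $\mathcal Z$, by the two operations of \S2.1. For each $e$ it vanishes outside finitely many components.

Let $\mathcal C$ be the stack over $\BB$ that classifies the finite subsets of these components having distinct images in $U$ and $\sum e=d$. Expanding the Euler product, we see that the coefficient of $z^d$ is the eigenvalue of
\[\sum_{\gamma\in\mathcal C_b(\kappa)}\Phi(\gamma)\mathsf T_\gamma.\]
Here $\mathsf T_\gamma$ sums over the modifications of type $\gamma$, and $\Phi(\gamma)$ is the product of $\varphi$ over the closed points of $\gamma$. The function $\Phi$ is geometric, by tensor induction. Taking polynomials in these operators defines $\mathsf T_{f,b}$.

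Now $\Tr(1_\cU\mathsf T_{\gamma_1}\cdots\mathsf T_{\gamma_s})$ is the cardinality of a groupoid. Its objects consist of $\mathcal E_0\in\cU_b(\kappa)$, a chain of modifications $\mathcal E_0\dashrightarrow\cdots\dashrightarrow\mathcal E_s$ of types $\gamma_1,\dots,\gamma_s$, and an isomorphism $\mathcal E_s\cong\mathcal E_0$ respecting the level structures. As $b$ and the $\gamma_i$ vary, these data form a stack that is representable and of finite type over $\cU$.

The stack $\cU$ carries a vector bundle on which its stabilizers act faithfully. One can take the direct image of a sufficiently positive twist of the universal bundle, plus the regular representation of the finite group defining $\BB$. Passing to the frame bundle, we write our stack as a finite disjoint union of quotients $[Z/GL_m]$, with $Z$ an algebraic space of finite type over $T$. By Hilbert's Theorem 90, the weighted sum of a geometric function over $[Z/GL_m]_t(\kappa)$ is its sum over $Z_t(\kappa)$ divided by $|GL_m(\kappa)|$. This is approximable.
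\end{proof}

\subsection{Proof of Proposition \ref{basic}}
Let $b=(j,\delta)$, and let $\mathbf Q_b$ be the set of $L$ such that $(j,L)\in\mathbf Q_\bt$ is fixed by $\delta\Fr_t$. Each such $L$ extends to a Weil local system on $Y_b$, uniquely up to a geometrically trivial twist on each connected component.

By the Langlands correspondence, $\mathbf Q_b$ is therefore in bijection with a set of classes of unitary cuspidal representations $\Sigma$, modulo twisting by characters of the degree. Geometric irreducibility means that no nontrivial such twist fixes $\Sigma$ (see \cite[2.1.3]{Yu1}). Since the conductor is $D$, the space of $K_1(D)$-fixed vectors of $\Sigma$ is a line \cite{JPSS}. By multiplicity one, the class of $\Sigma$ contributes to $\mathcal H_b$ the closed span of the restrictions of one cusp form to the various degrees.

The restriction to degree $0$ is nonzero. Indeed, on a component of rank $n$, the restriction to the degrees divisible by $n$ is an average of twists by $n$-th roots of unity. These twists lie in distinct cuspidal representations, so the average does not vanish. The centre permutes the degrees divisible by $n$ transitively.

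Let $\mathsf P_b$ be the orthogonal projection onto the sum of these contributions. By the choice of $\cU$, the set $\mathbf Q_b$ is finite and
\[\Tr(1_\cU\mathsf P_b)=|\mathbf Q_b|.\]
In the spectral decomposition, $\mathsf P_b$ is multiplication by the function $\phi$ of Proposition \ref{indicator}. So for $f\in\cA$ we have
\[\big|\Tr(1_\cU\mathsf T_{f,b})-|\mathbf Q_b|\big|\leq\mathrm{rank}(1_\cU)\cdot\sup_L|f(b,L)-\phi(b,L)|.\]
Proposition \ref{trace}, applied with $f=1$ and $\varepsilon=1$, shows that $\mathrm{rank}(1_\cU)\prec q^{a_0}$ for some $a_0$. By Proposition \ref{indicator}, we can choose $f$ so that the right-hand side is $\prec q^{-a}$ for any given $a$. Summing over $b$ and applying Proposition \ref{trace} completes the proof. \qed

\section{From $GL_n$ to reductive groups}

\subsection{Finiteness statements}\label{facts}
We use three facts about groups over $\Ql$.
\begin{enumerate}
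\item[(a)] A linear algebraic group has finitely many conjugacy classes of connected semisimple subgroups, and of finite subgroups of a given order. This is the classical rigidity of such subgroups.
\item[(b)] In a reductive group, the centralizers of reductive subgroups fall into finitely many conjugacy classes.
\item[(c)] A reductive subgroup $H\subseteq GL_n$ has a closed subgroup $H^\circ_\der A$ of index bounded in terms of $n$, with $A$ commutative and centralizing $H^\circ$.
\end{enumerate}
For (b), such a centralizer is that of a tuple of fixed length which spans the enveloping algebra of the subgroup in a faithful representation. The tuple has a closed orbit \cite{Ri}, and closed orbits have finitely many types of stabilizers \cite{Lu}. For (c), a subgroup of bounded index has the form $H^\circ_\der C$ with $C$ centralizing $H^\circ$. We can write $C=C^\circ\Phi$ with $\Phi$ finite \cite[5.11]{BS}, and apply Jordan's theorem to $\Phi$.

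\subsection{Simply connected groups}\label{sc}
Let $\Pi$ be admissible and let $\Gamma=\pi/\pi'$ be a finite quotient of $\Pi$. Let $M$ be a simply connected semisimple group with a pinning, on which $\Gamma$ acts preserving the pinning.

Let $I$ index the simple roots $\alpha_i$ and the fundamental weights $\omega_i$, and let $I'=\{i'\}$ be a second copy of $I$. Let $V_i$ and $V_{i'}$ be the representations of highest weights $\omega_i$ and
\[2\omega_i-\alpha_i=\sum_{j\neq i}n_{ij}\omega_j.\]
Put $A=I\sqcup I'$ and $\hG=\prod_{a\in A}GL(V_a)$. Letting $\Gamma$ permute highest weight vectors, we obtain an embedding $M\rtimes\Gamma\subseteq\hG\rtimes\Gamma$. A continuous cocycle $m:\Pi\to M$ thus gives a local system on the cover with fibre $A$. We call $m$ \emph{dense} if $m(\pi')$ is Zariski dense in $M$.

\begin{lemm}\label{dense}
This map from classes of dense cocycles to the set $\EE$ of \S\ref{setup} is injective, and its image is constructible.
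\end{lemm}
\begin{proof}
Let $\sigma$ be an element of $\EE$, and let $H'\subseteq\hG$ be the Zariski closure of $\sigma(\pi')$.

\emph{Step 1. The condition that $H'$ is conjugate to $M$ is constructible.} Let $\pi''$ be the intersection of the open subgroups of $\pi'$ that come from $\Pi$ and have index at most the bound in (c). It is open. We impose that each $V_a$ be irreducible under $\pi''$ and have trivial determinant on $\pi'$. By (c), the group $(H')^\circ_\der$ is then irreducible on each $V_a$. It has finite index in its normalizer in $\prod SL(V_a)$. So by (a) there are finitely many possibilities for $H'$ up to conjugation. Finitely many further conditions therefore express that
\begin{equation}\label{dimdata}
\dim W^{H'}=\dim W^M\quad\text{for all representations $W$ of $\hG$.}
\end{equation}

Assume \eqref{dimdata}. The representation ring of $M$ is $\ZZ[V_i]_{i\in I}$. Map it to that of $\pi'$ by $V_i\mapsto V_i\circ\sigma$. By \eqref{dimdata}, this map preserves scalar products. It also preserves dimensions, so it sends irreducibles to irreducibles. It sends $V_{i'}$ to $V_{i'}\circ\sigma$, because the difference has norm zero. By the main theorem of \cite{KLV}, a homomorphism of Grothendieck semirings that sends irreducibles to irreducibles comes from a homomorphism $\pi'\to M$ with dense image. So $H'$ is conjugate to $M$. The converse is clear.

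\emph{Step 2. Extension to $\pi$.} Suppose that $H'=M$, and let $\mathbb D=\mathbb G_m^A$ be the centre of $\hG$. An element of $\hG$ that normalizes $M$ fixes the class of each $V_i$. It therefore acts by an inner automorphism and lies in $M\mathbb D$. Thus $\sigma(\pi)\subseteq M\mathbb D\rtimes\Gamma$, and $\sigma$ defines a cocycle
\[c:\Gamma\to\mathbb D/Z(M).\]
It can be conjugated by $\mathbb D$ into $M\rtimes\Gamma$ if and only if $c$ is a coboundary.

Let $(e_a)$ be the standard basis of $X^*(\mathbb D)$. The characters of $\mathbb D/Z(M)$ are the preimage of the root lattice under the map sending $e_a$ to the highest weight of $V_a$. They have a $\Gamma$-stable basis
\[2e_i-e_{i'},\qquad\sum_{j\neq i}n_{ij}e_j-e_{i'}\qquad(i\in I).\]
By Shapiro's lemma, $c$ is a coboundary if and only if, for each $\beta$ in this basis, the character $\beta\circ c$ of the stabilizer $\Gamma_i$ is trivial.

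For these two kinds of $\beta$, take respectively
\[W=V_i^{\otimes2}\otimes V_{i'}^\vee,\qquad W=\bigotimes_{j\neq i}V_j^{\otimes n_{ij}}\otimes V_{i'}^\vee.\]
This is a representation of $\hG\rtimes\Gamma_i$. The space $W^M$ is a line, on which $\mathbb D$ acts by $\beta$. So $\Gamma_i$ acts on $W(\sigma)^{\pi'}$ by $\beta\circ c$ times a fixed character. The triviality of $\beta\circ c$ is thus a constructible condition.

\emph{Step 3. Injectivity.} Suppose that two dense cocycles become conjugate under $\hG$. After modifying one by a coboundary, they are conjugate by an element of $\mathbb D$ whose image in $\mathbb D/Z(M)$ is $\Gamma$-invariant. The group $(\mathbb D/Z(M))^\Gamma$ is connected, because $\Gamma$ permutes a basis of characters. So it is the image of $\mathbb D^\Gamma$, which centralizes $M\rtimes\Gamma$. The two cocycles are therefore conjugate by $Z(M)$.
\end{proof}

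\subsection{Charts}
Fix an admissible quotient $\Pi$. Let $\pi^0\subseteq\pi$ be the preimage of the intersection of the open subgroups of $\Pi$ whose index is at most the bound in (c), for a faithful representation of $G$. For a semisimple $\rho:\pi\to G$ with monodromy group $H$, put
\[C(\rho)=Z_G(\rho(\pi^0))^\circ,\qquad K(\rho)=H^\circ_\der\cdot Z(C(\rho))^\circ.\]
The group $K(\rho)$ is connected and reductive. It is normalized by $\rho(\pi)$ and centralized by $C(\rho)$.

\begin{lemm}\label{hull}
There is a finite list of pairs $(K,\widetilde K)$ of subgroups of $G$, with $K$ the identity component of $\widetilde K$, such that every semisimple $\rho:\Pi\to G$ has a conjugate with $K(\rho)=K$ and image in $\widetilde K$ for some pair of the list.
\end{lemm}
\begin{proof}
Let $H_0$ be the closure of $\rho(\pi^0)$. By (c), we have $H_0=H^\circ_\der Z(H_0)$. So $Z_G(H_0)$ is the centralizer of $Z(H_0)$ in $Z_G(H^\circ_\der)$. By (a) and (b), the pairs $(H^\circ_\der,Z_G(H_0))$ lie in finitely many conjugacy classes, and hence so do the groups $K=K(\rho)$.

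The group $Z(H_0)$ lies in the centre of $Z_G(H_0)$. The identity component of that centre lies in $Z(C(\rho))^\circ$. So $H_0\cap K$ has bounded index in $H_0$, and the image of $\rho$ in $N_G(K)/K$ has bounded order. We conclude by (a).
\end{proof}

For each pair of the list, choose a pinning of $K$. By \cite[5.11]{BS}, there is a finite subgroup $\Phi$ preserving the pinning with $\widetilde K=K\Phi$. Let $M$ be the simply connected cover of $K_\der$, and put $R=Z(K)^\circ$. The map
\[(M\times R)\rtimes\Phi\longrightarrow\widetilde K\]
is surjective. Its kernel is finite and lies in $Z(M)\times R\times(\Phi\cap Z(K))$, so it is abelian. We now make three choices, shrinking $T$ each time.

First, by Lemma \ref{H2}, there is an admissible $\Pi_1$ such that every homomorphism $\Pi_\bt\to\widetilde K$ lifts to a homomorphism $\Pi_{1,\bt}\to(M\times R)\rtimes\Phi$. Only finitely many module structures on the kernel occur here. We write a lift as $(m,s,\psi)$, where $\psi:\Pi_1\to\Phi$ is a homomorphism and $m,s$ are cocycles for the action through $\psi$.

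Second, let $\pi'$ be the intersection of the kernels of all homomorphisms $\Pi_1\to\Phi$, for all pairs of the list. It is open and $\GG$-stable. Put $\Gamma=\pi/\pi'$ and $\nu=|\Gamma|$.

Third, apply Lemma \ref{H2} to the modules $R[\nu]$. We get an admissible $\Pi_2$ such that every cocycle $s:\Pi_{1,\bt}\to R$ is the $\nu$-th power of a cocycle on $\Pi_{2,\bt}$. If $\chi$ is the restriction of the latter to $\pi'$, the class of $s$ is the corestriction $\cor(\chi)$.

A \emph{chart} is a pair $(K,\psi)$ as above such that the group $C_\psi=Z_G(K\psi(\pi^0))^\circ$ satisfies $Z(C_\psi)^\circ=R$. There are finitely many charts. Consider the pairs $x=(m,\chi)$, where $m$ is the class of a dense cocycle $\Pi_2\to M$ and $\chi:\pi'\to R$ is a $\pi$-equivariant homomorphism that factors through $\Pi_2$. To $x$ we attach the $G$-local system
\[\rho_x=m\cdot\cor(\chi)\cdot\psi.\]
The \emph{points of the chart} are the $x$ such that
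\begin{equation}\label{generic}
\dim Z_G(\rho_x(\pi^0))=\dim C_\psi.
\end{equation}

Choose a basis $B$ of $X^*(R)$. By Lemma \ref{dense}, we may regard $x$ as a local system on the cover with fibre $A=I\sqcup I'\sqcup(\Gamma\times B)$. On the components indexed by $B$, it consists of the coordinates of $\chi$.

Let $T'\to T$ be a finite \'etale cover over which the $\Gamma$-cover of $U_\be$ and its deck transformations are defined. Let $J$ be a disjoint union of copies of $T'$, one for each chart. The covers above then form a cover $Y\to U\times_TJ$. The points $j\in J_\be$ correspond to Galois conjugates of the charts, and these are again charts. Let $\PP\subseteq\EE$ be the set of points of all these charts, where $\EE$ is formed with $\Pi_2$. The set $\PP$ is $\GG$-stable, and $x\mapsto\rho_x$ is $\GG$-equivariant.

\begin{prop}\label{charts}
\begin{enumerate}
\item For a point $x$ of the chart $(K,\psi)$, the local system $\rho_x$ is semisimple and $K(\rho_x)=K$.
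\item Every semisimple $\rho:\Pi_\bt\to G$ is conjugate to $\rho_x$ for some $x\in\PP_\bt$.
\item For each chart and each representation $V$ of $G$, there are constructions $W_1,W_2$ such that $V(\rho_x)\oplus W_2(x)\cong W_1(x)$ for all $x$. The set $\PP$ is constructible.
\item The relation ``$\rho_x$ is conjugate to $\rho_{x'}$'' is constructible in $\PP\times\PP$, and its classes have bounded cardinality. The diagonal is constructible.
\end{enumerate}
\end{prop}
In (4), a pair of local systems is regarded as one local system on the disjoint union of the two covers.
\begin{proof}
(1) The closure of $\rho_x(\pi')$ lies in $K$ and maps onto its adjoint group. So it is reductive, and its identity component has derived group $K_\der$. The group $C(\rho_x)$ contains $C_\psi$, and they are equal by \eqref{generic}.

(2) Conjugate $\rho$ as in Lemma \ref{hull}, and lift it to $(m,s,\psi)$ with $s$ in the class $\cor(\chi)$. The cocycle $m$ is dense, because $K_\der=H^\circ_\der$. Since $C(\rho)$ centralizes $K$ and $K\psi(\pi^0)=K\rho(\pi^0)$, we have $C_\psi=C(\rho)$. So $(K,\psi)$ is a chart and \eqref{generic} holds.

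(3) Let $\widetilde R=\mathbb G_m^{\Gamma\times B}$ be the torus induced from $R$. By Shapiro's lemma, $x$ is a section with values in $(M\times\widetilde R)\rtimes\Gamma$. The norm map $\widetilde R\to R$ induces corestriction. So $\rho_x$ is the composite of this section with a fixed homomorphism to $G$. It suffices to show that every representation of $(M\times\widetilde R)\rtimes\Gamma$ is virtually a restriction from $\prod_{a\in A}GL(V_a)\rtimes\Gamma$.

An irreducible one is induced from $V_\lambda\otimes\tau$. Here $\lambda$ is a dominant weight of $M\times\widetilde R$ and $\tau$ is a representation of its stabilizer $\Gamma_\lambda$, which acts on $V_\lambda$ fixing the highest weight vector. Write $\lambda=(\lambda_a)$ in the basis indexed by $I\sqcup(\Gamma\times B)$. Then $\bigotimes_aV_a^{\otimes\lambda_a}$ is a representation of $\prod GL(V_a)\rtimes\Gamma_\lambda$. Its restriction is $V_\lambda$ plus representations with lower highest weights for $M$. We conclude by induction on the highest weight.

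Condition \eqref{generic} prescribes the dimension of the $\pi^0$-invariants in the adjoint representation, so it is constructible. The equivariance of $\chi$ says that certain tensor products of rank one local systems are trivial on $\pi'$. With Lemma \ref{dense}, this shows that $\PP$ is constructible.

(4) Let $x=(m,\chi)$ and $x'=(m',\chi')$ lie in the charts $(K,\psi)$ and $(K',\psi')$. Let $s,s'$ represent $\cor(\chi),\cor(\chi')$, and suppose that $g\rho_xg^{-1}=\rho_{x'}$. By (1), $g$ carries $K$ to $K'$. After changing $m'$ and $s'$ by coboundaries, we may assume that $g$ respects the pinnings. It induces isomorphisms $\theta:M\to M'$ and $\theta:R\to R'$. These belong to a finite set, since the normalizer of a torus in $G$ acts on it through a finite group.

The elements $g\psi(w)g^{-1}$ and $\psi'(w)$ preserve the pinning of $K'$ and are congruent modulo $K'$. Hence $g\psi g^{-1}=z\psi'$ with $z:\pi\to Z(K')$, and $\theta$ is $\pi$-equivariant. Comparing the two sides of $g\rho_xg^{-1}=\rho_{x'}$, we get
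\[m'=\theta(m)z_1,\qquad s'=\theta(s)z_2,\qquad z=z_1z_2,\]
where $z_1$ is a cocycle with values in $Z(M')$.

Put $\xi=\chi'/\theta(\chi)$. Then $\cor(\xi)$ is the class of $z_2$. As $z$ is trivial on $\pi'$, the homomorphism $\xi^\nu=z_2|_{\pi'}$ is killed by $|Z(M')|$. Since $\Pi_2$ is finitely generated, $z_1$ and $\xi$ belong to finite sets.

Thus $x'$ is the image of $x$ under one of the finitely many maps
\[(m,\chi)\longmapsto(\theta(m)z_1,\theta(\chi)\xi)\]
that arise in this way. The same computation, read backwards, shows that each of these maps preserves the conjugacy class of $\rho$ at every point of the chart. So the relation is the union of their graphs in $\PP\times\PP$, and its classes are bounded.

In terms of local systems, such a map permutes the components indexed by $I\sqcup I'$, forms tensor products of the rank one components, and twists by characters of finite order. Its graph is therefore defined by isomorphisms between irreducible local systems, and these are conditions on $h$. The same applies to the identity map.
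\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{main}}
A finite radicial morphism changes neither the points nor the sheaves. So by noetherian induction, it suffices to prove the theorem for a normal integral $T$, after shrinking.

Choose an admissible $\Pi$ whose defining cover $U_N$ trivializes the finite parts $r_i$ of $\RR$. Every $G$-local system on $U_\bt$ with local monodromy $\RR$ then factors through $\Pi_\bt$. After shrinking $T$, the local monodromies $\RR$ at $\bt$ and at $\be$ correspond under specialization.

In case iii we may assume that $H^\circ$ is semisimple. Otherwise there are no fixed points, because the radical of the geometric monodromy group of a Weil sheaf is unipotent \cite[1.3.9]{De80}.

Let $\PP(E)$ be the set of $x\in\PP$ with $\rho_x\in E_\be$. It is $\GG$-stable. We check that it is constructible.

\emph{Local monodromy.} Let $V_0$ be a faithful representation of $G$, and $y\in S_\be$. The homomorphisms $I_y\to G$ that are isomorphic to $\RR_y$ in $V_0$ are quasi-unipotent, and their finite parts have a given kernel. By (a) and the finiteness of unipotent classes, they form finitely many conjugacy classes. So equivalence to $\RR_y$ can be tested on finitely many representations $V$. For each of these, it suffices to prescribe the multiplicities of the indecomposable summands of $V(\RR_y)$. This is constructible by Lemma \ref{local} and Proposition \ref{charts}(3).

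\emph{Global conditions.} Case ii adds no condition. Irreducibility says that $h$ of the adjoint local system equals $\dim Z(G)$.

In case iii, the monodromy group of $\rho_x$ is generated by $K_\der$ and the closure of the image of $\cor(\chi)\psi$. So its conjugacy class depends only on the chart and on $\chi$. If it is conjugate to $H$, then $K_\der$ is its identity component, and $\chi^\nu$ takes values in its intersection with $R$. That intersection has order at most $|\pi_0(H)|\,|Z(H^\circ)|$. So $\chi$ lies in a finite set, and the condition is constructible.

By Proposition \ref{charts}, the map $\PP(E)_\bt\to E_\bt$ is surjective and commutes with $\Fr_t$, and its fibres have bounded cardinality. For $d\geq1$, let $\PP^{(d)}$ be the set of $d$-tuples of distinct elements of $\PP(E)$ that have the same image. It is a constructible set for a cover of $U\times_TJ^d$. It is stable under $\GG\times\mathfrak S_d$, and it is empty for large $d$.

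For a permutation $\tau$ of a nonempty finite set $F$, we have
\[\sum_{d\geq1}(-1)^{d-1}\Tr(\tau,\Lambda^d\mathbb C^F)=1-\det(1-\tau,\mathbb C^F)=1.\]
Apply this to $\Fr_t$ acting on the fibre above each element of $E_\bt^{\Fr_t}$. We obtain
\[|E_\bt^{\Fr_t}|=\sum_{d\geq1}\frac{(-1)^{d-1}}{d!}\sum_{\delta\in\mathfrak S_d}\mathrm{sgn}(\delta)\,\big|(\PP^{(d)}_\bt)^{\delta\Fr_t}\big|.\]
The sets on the right are finite by Theorem \ref{GLn}. Each fixed element of $E_\bt$ comes from one of them, so $E_\bt^{\Fr_t}$ is finite too. By Theorem \ref{GLn} the right-hand side is approximable, and Lemma \ref{borel} completes the proof. \qed

\subsection{Proof of the corollaries}
\begin{proof}[Proof of Corollary \ref{pic}]
We may assume that the genus $g$ is constant. Put $P(t)=|\Pic^0_{X_t}(\kappa)|$. Then
\[P(t)=q^g\det(1-\Fr_t^{-1},H^1(X_\bt,\Ql)).\]
Expanding the inverse of the determinant in symmetric powers shows that $1/P$ is approximable.

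The $Z(G)^\circ$-local systems on $X_\bt$ fixed by $\Fr_t$ form a group of order $P(t)^r$, which acts on $E_\bt^{\Fr_t}$ by twisting. The stabilizers are killed by the degree $e$ of the isogeny $Z(G)^\circ\to G/G_\der$. So their orders divide $e^{2gr}$, and $|E_\bt^{\Fr_t}|/P(t)^r$ is approximable with bounded denominators.

Lemma \ref{borel} gives a geometric function $N'$ with $|E_\bt^{\Fr_t^k}|=P(t_k)^rN'(t_k)$ for large $k$. Both sides are exponential sums in $k$, so the equality holds for all $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nf}]
Away from finitely many primes, $\mathcal N$ is lisse and so gives a virtual Galois representation. Under the hypothesis, its character is not identically zero. The character is therefore nonzero on an open subset of the Galois group, and we apply Chebotarev's theorem.
\end{proof}

\subsection{Tame monodromy}
It remains to justify a statement made in the introduction.

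\begin{lemm}\label{tame}
Let $G$ be connected. A homomorphism $I_x\to G$ that is equivalent to a tame quasi-unipotent one is conjugate to it.
\end{lemm}
\begin{proof}
Both homomorphisms are tame. Let $su$ and $s'u'$ be the Jordan decompositions of the images of a generator, so that $s$ and $s'$ have finite order. Choose homomorphisms from $SL_2$ to $Z_G(s)$ and $Z_G(s')$ through $u$ and $u'$. Let $\lambda$ and $\lambda'$ be their restrictions to the diagonal torus.

The trace of $s\lambda(a)$ in a representation is determined by the Jordan form of $su$. So $s\lambda(a)$ and $s'\lambda'(a)$ are conjugate for every $a$. Take $a$ of infinite order and pass to Zariski closures. We find that $(s,\lambda)$ and $(s',\lambda')$ are conjugate. By Malcev's theorem, two $\mathfrak{sl}_2$-triples of $Z_G(s)$ with the same semisimple element are conjugate. Hence $su$ is conjugate to $s'u'$.
\end{proof}

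\begin{thebibliography}{ABPS}
\bibitem[AY]{AY} T. Abe, H. Yu, \emph{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293.
\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, \emph{Depth and the local Langlands correspondence}, Progr. Math. 319 (2016), 17--41.
\bibitem[Bo]{Bo} \'E. Borel, \emph{Sur une application d'un th\'eor\`eme de M. Hadamard}, Bull. Sci. Math. 18 (1894).
\bibitem[BS]{BS} A. Borel, J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964).
\bibitem[CX]{CX} L. Cai, B. Xu, \emph{Isolation of the cuspidal spectrum: the function field case}, arXiv:2104.09825.
\bibitem[De80]{De80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[De15]{De15} P. Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque 369 (2015).
\bibitem[DF]{DF} P. Deligne, Y. Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. 178 (2013), 921--982.
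\bibitem[Dr]{Dr} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).
\bibitem[Dw]{Dw} B. Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. 82 (1960).
\bibitem[ESS]{ESS} H. Esnault, M. Shusterman, V. Srinivas, \emph{Finite presentation of the tame fundamental group}, Selecta Math. 28 (2022); arXiv:2102.13424.
\bibitem[FN]{FN} E. Frenkel, B. C. Ng\^o, \emph{Geometrization of trace formulas}, Bull. Math. Sci. 1 (2011).
\bibitem[Fu]{Fu} T. Fukayama, \emph{The number of cuspidal representations over a function field and its behavior under base changes}, arXiv:2504.20564.
\bibitem[Gr]{Gr} B. Gross, \emph{Irreducible cuspidal representations with prescribed local behavior}, Amer. J. Math. 133 (2011), 1231--1258.
\bibitem[Ha]{Ha} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).
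\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981); correction by H. Jacquet, Pacific J. Math. 260 (2012).
\bibitem[KLV]{KLV} D. Kazhdan, M. Larsen, Y. Varshavsky, \emph{The Tannakian formalism and the Langlands conjectures}, Algebra Number Theory 8 (2014); arXiv:1006.3864.
\bibitem[Ko]{Ko} M. Kontsevich, \emph{Notes on motives in finite characteristic}, Progr. Math. 270 (2009).
\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[Lan]{Lan} R. Langlands, \emph{Beyond endoscopy}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[Lar]{Lar} M. Larsen, \emph{On the conjugacy of element-conjugate homomorphisms}, Israel J. Math. 88 (1994).
\bibitem[LP]{LP} M. Larsen, R. Pink, \emph{Determining representations from invariant dimensions}, Invent. Math. 102 (1990), 377--398.
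\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem[MW1]{MW1} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'ENS 22 (1989).
\bibitem[MW2]{MW2} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Ri]{Ri} R. W. Richardson, \emph{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. 57 (1988).
\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224.
\bibitem[ST]{ST} W. Sawin, N. Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).
\bibitem[Yu1]{Yu1} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).
\bibitem[Yu2]{Yu2} H. Yu, \emph{$\ell$-adic local systems and Higgs bundles: the generic case}, arXiv:2304.06637.
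\bibitem[Yu3]{Yu3} H. Yu, \emph{Rank 2 $\ell$-adic local systems and Higgs bundles over a curve}, arXiv:2301.13157.
\bibitem[Yu4]{Yu4} H. Yu, \emph{Number of cuspidal automorphic representations and Hitchin's moduli spaces}, arXiv:2110.13858.
\end{thebibliography}
\end{document}
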